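# Minimal Submanifolds and Mean Curvature Flows as Bubbling Sets of the Yang–Mills Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed embedded minimal submanifold of codimension four with spin normal bundle, in any closed Riemannian manifold of dimension $n\ge5$, is the singular set at infinite time of a smooth global solution of the Yang–Mills flow. No stability, nondegeneracy or calibration is assumed. We also prove that every smooth mean curvature flow of closed embedded submanifolds of codimension four with spin normal bundle is the bubbling set of a family of smooth Yang–Mills flows. The structure group is $\mathrm{Sp}(r)$ with $4r\ge n-2$, which includes $\mathrm{SU}(2)$ for $n=5,6$.

**Mathematics Subject Classification (2020):** Primary 53C07; Secondary 35B25, 53E10, 58E15.

**Key words:** Yang–Mills flow, instanton bubbling, minimal submanifold, mean curvature flow, matched asymptotic expansion, spectral estimate

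## 1 Introduction

This paper concerns the concentration of curvature in the Yang–Mills flow
$$\partial_tA=-d_A^*F_A\qquad\text{on }M\times I.\tag{1.1}$$
Here $(M,g)$ is a closed Riemannian manifold of dimension $n\ge5$, and $A$ is a connection on a quaternionic Hermitian bundle of rank $r$. The structure group is thus $\mathrm{Sp}(r)$, and $\mathrm{Sp}(1)=\mathrm{SU}(2)$.

Equation (1.1) is the gradient flow of $\frac12\int|F_A|^2$. This energy is scale invariant in dimension four, so it can concentrate on sets of codimension four. In the simplest situation a small instanton sits in each normal space of a submanifold $\Sigma$, the connection approaches a smooth connection $B$ elsewhere, and
$$|F_A|^2\,d\mathrm{vol}\ \rightharpoonup\ |F_B|^2\,d\mathrm{vol}+8\pi^2\,\mathcal H^{n-4}|_\Sigma .\tag{1.2}$$
We ask which pairs $(B,\Sigma)$ occur.

The size and the framing of the instantons form a twisted spinor $s$ on $\Sigma$. In the notation of Section 2, the limit problem is
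$$\partial_tB=-d_B^*F_B,\qquad V=H,\tag{1.3}$$
$$D_ts=-\nabla^*\nabla s+\tfrac14(\operatorname{tr}\mathcal K)\,s-\sum_{\alpha<\beta}F_B(\nu_\alpha,\nu_\beta)\,s\,\nu_\alpha^*\nu_\beta ,\tag{1.4}$$
where $V$ and $H$ are the normal velocity and the mean curvature vector of $\Sigma_t$. Assume that the normal bundle is spin and that $4r\ge n-2$. We show that every smooth solution of (1.3) on $[0,T]$ is a limit of smooth solutions of (1.1) in the sense of (1.2). We also show that every stationary solution of (1.3) is the limit of a *single* solution of (1.1) as $t\to\infty$.

Much of the earlier work concerns compactness. Tian [21] proved that the bubbling set of a sequence of Yang–Mills connections is rectifiable, and that it is stationary if the limit connection is. For the flow, the singular set was analyzed by Hong and Tian [10], Kelleher and Streets [11], Waldron [22], and Casey, Chan and Hong [7]. In particular, it is $(n-4)$-rectifiable at infinite time. Sibley and Wentworth [18] identified this set for holomorphic bundles over Kähler manifolds. Oliveira and Waldron [13] gave conditions under which it is calibrated.

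Less is known about prescribing the bubbling set. Brendle [6] reduced the construction of Yang–Mills connections concentrating on a minimal submanifold to a balancing condition. The scale and framing part of this condition corresponds, to leading order, to the stationary form of (1.4) with $F_B=0$. It need not be solvable. Walpuski [23], following Donaldson and Segal [9], obtained bubbling along associative and Cayley submanifolds that carry a Fueter section. Infinite-time bubbling at points in dimension four was obtained in [16, 19].

In gauge theories with a Higgs field, the size of the core is fixed by a parameter. There, nondegenerate minimal submanifolds of codimension two and three are concentration sets [4, 5], and the abelian flow converges to mean curvature flow [15]. We know of no earlier realization of general minimal submanifolds or mean curvature flows by (1.1).

We combine approximate solutions of high order with a lower bound for the linearized operator. This scheme comes from the work of de Mottoni and Schatzman, of Chen, and of Alikakos, Bates and Chen on phase field equations [1, 8]. In (1.1) the linearization has no spectral gap, and the width $|s|$ of the core is an unknown that must not vanish. To avoid the balancing condition we let $s$ decay. We build it from eigensections in a narrow window high in the spectrum, which keeps it free of zeros. The unstable and slowly decaying modes are removed by a finite-rank feedback, as in the stabilization of parabolic equations, and by Lyapunov–Perron integration from $t=\infty$.

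Section 2 fixes the notation, describes the instanton and proves the spectral estimate. In Section 3 we show that a sufficiently accurate approximate solution is close to a true one. Section 4 constructs the approximate solutions. The main theorem is stated and proved in Section 5.

## 2 Preliminaries

### 2.1 Notation and Standing Assumptions

Put $m=n-4$. Quaternionic spaces are right $\mathbb H$-modules. Endomorphisms carry the inner product $2\operatorname{Re}\operatorname{tr}(T^*T')$, and $|F|^2=\sum_{i<j}|F_{ij}|^2$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm at a fixed time.

Let $E_0\to M$ be a quaternionic Hermitian bundle of rank $r$, and let $\Sigma_t\subset M$ be closed embedded $m$-manifolds. We treat two cases together.

* **(F)** $I=[0,T]$, $B(t)$ is a smooth solution of (1.1) on $E_0$, and $\Sigma_t$ is a smooth mean curvature flow. We set $\varepsilon=\varepsilon_0$ and $\ell=1$.
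* **(S)** $I=[0,\infty)$, $B$ is a Yang–Mills connection on $E_0$, and $\Sigma_t=\Sigma$ is minimal. We set $\varepsilon=\varepsilon_0e^{-\mu t}$ and $\ell=\varepsilon^{-\delta}$.

The parameter $\delta>0$ is small, $\mu>0$ may depend on $\delta$, and $\varepsilon_0$ is chosen last. Constants $C$ may depend on $\delta$ and $\mu$, but not on $\varepsilon_0$ or $t$. We write
$$x\lesssim y\quad\text{if}\quad x\le C\ell^jy\ \text{ with an exponent } j\text{ independent of }\delta,\mu,\varepsilon_0,t .$$
Thus a quantity $\lesssim\varepsilon^\theta$ with $\theta>0$ is as small as we wish if first $\delta$ and then $\varepsilon_0$ are small. This will be used only finitely many times.

**Geometry.** Let $X=M\times I$, and let $Y\subset X$ be the track of $\Sigma_t$, parametrized with velocity $H$. Let $N\to Y$ be the normal bundle of $\Sigma_t$, and let $h$ be the second fundamental form. We use orthonormal frames $e_a$ of $T\Sigma_t$ and $\nu_\alpha$ of $N$, and define a symmetric endomorphism of $N$ by
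$$\langle\mathcal Kz,z\rangle=\sum_{a,b}\langle h_{ab},z\rangle^2+\sum_a\langle \mathrm{Rm}(e_a,z)z,e_a\rangle .$$

We assume that $N$ is orientable and spin. Then $N=\operatorname{Hom}_{\mathbb H}(S^+,S^-)$ for quaternionic line bundles $S^\pm$, to which the normal connection lifts. Put
$$\mathcal S=\operatorname{Hom}_{\mathbb H}(S^+,E_0|_Y),\qquad\mathcal V=\mathcal S\oplus N .$$
On $\mathcal V$ we use the inner product $\langle u,u'\rangle=\operatorname{Re}u^*u'$, and also the metric
$$\gamma(u,u)=8\pi^2|\sigma|^2+4\pi^2|\xi|^2,\qquad u=(\sigma,\xi).$$
The operator
$$\mathcal J(s,\eta)=\Big(\nabla^*\nabla s-\tfrac14(\operatorname{tr}\mathcal K)s+\sum_{\alpha<\beta}F_B(\nu_\alpha,\nu_\beta)s\,\nu_\alpha^*\nu_\beta,\ \ \nabla^*\nabla\eta-\mathcal K\eta\Big)$$
is self-adjoint for $\gamma$.

The normal exponential map identifies a neighborhood of $Y$ with $\{|z|<3R_0\}\subset N$, for a small fixed $R_0$. Let $\partial_\alpha$ be the vertical fields, and let $D_a,D_t$ be the horizontal lifts of $e_a$ and of the time direction of $Y$. Let $\omega$ be the volume density of $g$ in the frame $(D_a,\partial_\alpha)$, and let $\omega_f$ be that of the metric $g_f$ induced on the fibers. The Jacobi equation gives
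$$\begin{gathered}g_{ab}=\delta_{ab}+O(|z|),\qquad g_{a\beta}=O(|z|^2),\qquad g_{\alpha\beta}=\delta_{\alpha\beta}+O(|z|^2),\\ \log(\omega/\omega_f)=-\langle H,z\rangle-\tfrac12\langle\mathcal Kz,z\rangle+O(|z|^3),\\ \partial_t=D_t-H^\alpha\partial_\alpha+O(|z|)D_a+O(|z|^2)\partial_\alpha ,\end{gathered}\tag{2.1}$$
with smooth remainders. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R=\chi(|z|/R)$.

**The equation.** For a connection $A$ over $X$ define the spatial one-form
$$\mathcal R(A)=\iota_{\partial_t}F_A+d_A^*F_A ,$$
where $d_A$ and $d_A^*$ are spatial operators. If $\mathcal R(A)=0$, then $A$ solves (1.1) in temporal gauge. For a spatial one-form $a$, the Weitzenböck formula gives
$$\begin{gathered}\mathcal R(A+a+\varphi\,dt)=\mathcal R(A)+\nabla_ta+L_Aa-d_A(\varphi+d_A^*a)+\mathcal Q(a,\varphi),\\ (L_Aa)_j=\nabla^*\nabla a_j+\mathrm{Ric}_{ij}a^i+2[F_{ij},a^i].\end{gathered}\tag{2.2}$$
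Here $\mathcal Q=[\varphi,a]+a*\nabla a+a*a*a$, and $*$ denotes fixed bilinear contractions.

**Weighted classes.** Let $\rho=(\varepsilon^2+|z|^2)^{1/2}$ near $Y$, extended so that it is comparable to $1$ elsewhere. Let $w=\varepsilon^k\rho^l$. We write $f\in\mathcal O(w)$ if $f$ and each of its iterated covariant derivatives along $\rho\partial_\alpha$, $D_a$, $D_t$ has norm $\lesssim w$. Away from $Y$ all derivatives are included. Constants and exponents may depend on the number of derivatives. The same notation is used on $Y$ and on the total space of $N$.

These are classes of conormal type. Weights multiply under products, a horizontal derivative preserves the class, and a vertical derivative costs $\rho^{-1}$. A fixed smooth tensor vanishing to order $j$ on $Y$ lies in $\mathcal O(\rho^j)$.

Some linear problems will contain a real parameter $\lambda$ and be posed on an interval $I'$. In case (F), $\lambda=0$ and $I'=I$. In case (S), $I'=[t_0,\infty)$ and $|\lambda|\lesssim1$ on $I'$. All estimates are uniform in $t_0$ and $\lambda$.

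**Lemma 2.1.** *Let $\mathcal P$ be $D_t+\mathcal J$ on $Y$, or $\nabla_t+L_B$ on $X$. If $f$ and each of its derivatives is $\lesssim\varepsilon^k$ on $I'$, then $(\mathcal P-\lambda)a=f$ has a solution with the same property.*

*Proof.* In case (F), solve with zero initial value.

In case (S), first consider $\dot x+\kappa x=f$ with $\kappa\in\mathbb R$ and $|f|\le\varepsilon^{k'}$. Integrate from $\infty$ if $\kappa\le(k'-\delta)\mu$, and from $t_0$ otherwise. Duhamel's formula gives, in both cases,
$$|x|\le(\delta\mu)^{-1}\ell\,\varepsilon^{k'} .\tag{2.3}$$

For the given equation choose $k'=k-j\delta$ with $\|f\|\le C\varepsilon^{k'}$. Split the spectrum of the time-independent operator $\mathcal J-\lambda$, or $L_B-\lambda$, at $(k'-\delta)\mu$, and apply the same rule to the two parts. On the lower part, each Sobolev norm is $\lesssim$ the $L^2$ norm. On the upper part we argue in each Sobolev norm. The additional power of the increasing function $\ell$ can be taken out of the forward integral. Time derivatives are estimated from the equation. $\square$

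### 2.2 The Instanton

We use the ADHM description [2]. For $\psi\in\mathbb H^{r+1}\setminus\{0\}$ let $P=1-|\psi|^{-2}\psi\psi^*$. Then
$$P\,dP=-|\psi|^{-2}P\,d\psi\,\psi^* ,\tag{2.4}$$
and the connection $P\,d$ on $\psi^\perp$ has curvature
$$\Omega(u,u')=|\psi|^{-2}P(uu'^*-u'u^*)P .$$

Let $p=(s,\eta)\in\mathbb H^r\oplus\mathbb H$ with $s\neq0$. Pull this connection back by $z\mapsto\psi=(s,x)$, where $x=z+\eta$. With $e=(0,1)$, we obtain a connection $\nabla^\circ$ on $\mathbb R^4=\mathbb H$ with curvature
$$F^\circ=|\psi|^{-2}Pe\,dz\wedge d\bar z\,e^*P .$$
We orient $\mathbb R^4$ so that $F^\circ$ is anti-self-dual. Then $\Theta=d\bar z\wedge dz$ is self-dual.

For $u\in\mathbb H^{r+1}$ define the one-form $Z(u)=\Omega(u,e\,dz)$. Let $\nabla_u$ denote covariant differentiation with respect to $p$. The first two identities below are classical, see [14].

**Lemma 2.2.** *The forms $Z(u)$ satisfy $d^*Z(u)=0$ and $d^+Z(u)=0$ with respect to $\nabla^\circ$. Moreover, $|F^\circ|^2=48|s|^4|\psi|^{-8}$ and*
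$$\int|F^\circ|^2=8\pi^2,\qquad\int\langle Z(u),Z(u')\rangle=\gamma(u,u'),\qquad\int\langle\nabla_uZ(u'),Z(u'')\rangle=0,$$
$$\int\langle\iota_{\mathcal Kz}F^\circ,Z(u)\rangle=-\gamma\big((\tfrac14(\operatorname{tr}\mathcal K)s,\mathcal K\eta),u\big).$$

*Proof.* By the Bianchi identity, $dZ(u)=\nabla_uF^\circ$, which is anti-self-dual.

Let $i_\beta$ be the standard basis of $\mathbb H$. Then $\sum i_\beta wi_\beta=\sum\bar i_\beta w\bar i_\beta=-2\bar w$ and $\sum i_\beta w\bar i_\beta=4\operatorname{Re}w$. Write $Z(u)_\beta=T_\beta-T_\beta^*$ with $T_\beta=|\psi|^{-2}Pu\,\bar i_\beta e^*P$. By (2.4),
$$\sum_\beta\nabla^\circ_\beta T_\beta=-4|\psi|^{-4}\langle\psi,u\rangle Pee^*P .$$
This is Hermitian, so $d^*Z(u)=0$.

For $u=(\sigma,\xi)$ the same identities give
$$\begin{aligned}|Z(u)|^2&=|\psi|^{-4}\big(16|Pu|^2|Pe|^2+8|e^*Pu|^2\big)\\&=|\psi|^{-8}\Big(24|s|^4|\xi|^2-48|s|^2\langle\xi,xs^*\sigma\rangle+16|s|^2|\psi|^2|\sigma|^2+(8|x|^2-16|s|^2)|s^*\sigma|^2\Big).\end{aligned}\tag{2.5}$$
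Taking $\sigma=0$ gives $|F^\circ|^2$. The first two integrals follow from
$$\int|\psi|^{-6}=\frac{\pi^2}{2|s|^2},\qquad\int|\psi|^{-8}=\frac{\pi^2}{6|s|^4},\qquad\int|x|^2|\psi|^{-8}=\frac{\pi^2}{3|s|^2}.$$

Polarizing (2.5), we find
$$\langle\iota_{\mathcal Kz}F^\circ,Z(u)\rangle=24|\psi|^{-8}\big(|s|^4\langle\mathcal Kz,\xi\rangle-|s|^2\langle\mathcal Kz,xs^*\sigma\rangle\big).$$
Insert $z=x-\eta$. The spherical mean of $\langle\mathcal Kx,xw\rangle$ is $\frac14|x|^2\operatorname{tr}\mathcal K\operatorname{Re}w$, and the last formula follows.

Finally, the trilinear integral is skew in $(u',u'')$ because $\gamma$ does not depend on $p$. It is symmetric in $(u,u')$ because $\nabla_uZ(u')-\nabla_{u'}Z(u)=-d\,\Omega(u,u')$ and $d^*Z(u'')=0$. A trilinear form with both symmetries vanishes. $\square$

Let $a=(a_N,a_T)$ have four normal components $a_\beta$ and $m$ tangential components $a_b$. The model operator is
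$$(L^\circ a)_\beta=\nabla^{\circ*}\nabla^\circ a_\beta+2[F^\circ_{\alpha\beta},a_\alpha],\qquad(L^\circ a)_b=\nabla^{\circ*}\nabla^\circ a_b .$$
Since $F^\circ$ is anti-self-dual, its quadratic form is
$$Q^\circ(a)=\int|d^*a_N|^2+2|d^+a_N|^2+|\nabla^\circ a_T|^2 .\tag{2.6}$$
We call $a$ *normalized* if $\int|F^\circ|^2\langle a,Z(u)\rangle=0$ for all $u$. Let $\mathrm{Sym}^l$ be the Fréchet space of forms with $|(\nabla^\circ)^ja|\le C_j(1+|x|)^{l-j}$ for all $j$.

**Lemma 2.3.** *Let $0<\theta<2$.*

(a) *For $f\in\mathrm{Sym}^{-\theta-2}$ there are a unique $u$ and a unique normalized $a\in\mathrm{Sym}^{-\theta}$ with $L^\circ a=f-|F^\circ|^2Z(u)$. The map $f\mapsto a$ is continuous.*

(b) *Normalized forms in $\dot H^1(\mathbb R^4)$ satisfy $\|\nabla^\circ a\|^2\le CQ^\circ(a)$, with $C$ independent of $p$.*

*Proof.* Near infinity the connection form is $O(|x|^{-3})$ in a suitable gauge, so $L^\circ$ is asymptotic to the Euclidean Laplacian. We use the following result [12]. For $0<\theta<2$, such a formally self-adjoint elliptic operator is Fredholm of index zero between the weighted Hölder spaces $C^{j+2,1/2}_{-\theta}\to C^{j,1/2}_{-\theta-2}$, and its kernel does not depend on $\theta$.

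For $\theta=3/2$ we may integrate by parts, so elements of the kernel satisfy $Q^\circ(a)=0$. Hence $a_T=0$, and $a_N$ is a pair of harmonic spinors of one chirality with values in the complexified adjoint bundle. Under stereographic projection these spinors grow at most like $\mathrm{dist}^{-3/2}$ at the pole, so they extend over $S^4$.

The complexified adjoint bundle is the sum of the adjoint bundle of the basic $\mathrm{SU}(2)$ instanton, $2r-2$ copies of its fundamental bundle, and a trivial bundle. By the index theorem and the Weitzenböck vanishing on $S^4$, as in [3], these three types of bundle carry $4$, $1$ and $0$ independent harmonic spinors. The kernel therefore has dimension at most $2(4+2r-2)=4r+4$. By Lemma 2.2 it consists exactly of the forms $Z(u)$. The range is orthogonal to these forms and has the same codimension. This gives (a).

For (b), note that the term containing $F^\circ$ is compact on $\dot H^1$. If the inequality failed, a limit would be a nonzero normalized element of the kernel in $\dot H^1\subset L^4$. By elliptic estimates it would be $O(|x|^{-1})$, contradicting (a). The constant is independent of $p$ by invariance under translations, dilations and $\mathrm{Sp}(r)$. $\square$

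### 2.3 Glued Connections

Near $Y$, identify $E_0$ with the pull-back of $E_0|_Y$ by $B$-parallel transport along normal geodesics. Pull back $S^\pm$ with their connections, and put $W=E_0\oplus S^-$. The resulting connection $\nabla^W$ differs from the pull-back connection by $O(|z|)$. Let $P_0$ be the projection of $W$ onto $E_0$.

Let $p=(s,\eta)\in\mathcal O(\varepsilon)$ be a section of $\mathcal V$ with $\varepsilon\lesssim|s|$. Then
$$\psi=z+\chi_{R_0}\,p\ \in\operatorname{Hom}_{\mathbb H}(S^+,W)$$
has no zeros. Let $E_p=\psi^\perp$, with the connection $A_p=P\nabla^W$. For $|z|\ge2R_0$ this pair equals $(E_0,B)$, so it extends to all of $X$. The objects of Section 2.2 are defined on each normal space, using $p(y,t)$.

From $zz^*=|z|^2(1-P_0)$ we get
$$\begin{gathered}|\psi|^{\pm1}\in\mathcal O(\rho^{\pm1}),\qquad P-P_0\in\mathcal O(\varepsilon\rho^{-1}),\qquad P\nu_\alpha\in\mathcal O(\varepsilon\rho^{-1}),\\ F^\circ\in\mathcal O(\varepsilon^2\rho^{-4}),\qquad Z\in\mathcal O(\varepsilon\rho^{-3}).\end{gathered}\tag{2.7}$$
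In particular, $\nabla^W$ and $A_p$ define the same weighted classes.

The Gauss equation reads
$$F_{A_p}=G+PF^WP,\qquad G=\Omega(\nabla\psi,\nabla\psi).$$
Since $\nabla_\alpha\psi=\nu_\alpha+\mathcal O(\varepsilon\rho)$ and $\nabla_{D_a}\psi=D_ap+\mathcal O(\varepsilon\rho)$, we have
$$G_{\alpha\beta}-F^\circ_{\alpha\beta},\qquad G_{a\beta}-Z(D_ap)_\beta,\qquad G_{ab}\qquad\text{all lie in }\mathcal O(\varepsilon^2\rho^{-2}).\tag{2.8}$$
Here a Latin index may also stand for $D_t$.

Put $\mathcal L=\nabla_t+L_{A_p}$. On the fibers of $\{|z|\le R_0\}$, $A_p$ differs from $\nabla^\circ$ by $\mathcal O(\rho)$. Hence (2.1) and (2.8) give the inner comparison
$$\mathcal Lc-L^\circ c\in\mathcal O(\rho^{-1}w)\quad\text{on }\{|z|\le R_0\},\qquad c\in\mathcal O(w).\tag{2.9}$$
Next, $\nabla P\in\mathcal O(\varepsilon\rho^{-2})$ and $F_{A_p}-F_B\in\mathcal O(\varepsilon\rho^{-3})$. For $\mathfrak{sp}(E_0)$-valued $a\in\mathcal O(w)$ this gives the outer comparison
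$$\mathcal L(PaP)-P(\nabla_ta+L_Ba)P\in\mathcal O(\varepsilon\rho^{-3}w).\tag{2.10}$$

Let $q$ be a section of $\mathcal V$, and let $c$ and $f$ be $\mathfrak{sp}(E_p)$-valued spatial one-forms. We use the following terms.

* The error $f$ has *order $k$* if $f\in\mathcal O(\varepsilon^k\rho^{-3})$.
* The pair $(q,c)$ has *order $k$* if $q\in\mathcal O(\varepsilon^{k-1})$ and $c\in\mathcal O(\varepsilon^k\rho^{-1})$.
* A pair $(p,b)$ is *admissible* if it has order $2$ and $\varepsilon\lesssim|s|$.

For an admissible pair we define a connection over $X$ and a spatial one-form by
$$A(p,b)=A_p+b-(d_{A_p}^*b)\,dt,\qquad v(q,c)=\Omega(\chi_{R_0}q,\nabla\psi)+c .$$
As in (2.8),
$$v(q,0)=\chi_{R_0}Z(q)+\mathcal O(\varepsilon\rho^{-2})\,q .\tag{2.11}$$

### 2.4 Spectral Estimate

**Proposition 2.4.** *Let $(p,b)$ be admissible and $L=L_{A(p,b)}$. There is $\Lambda_0\lesssim1$ such that, at each time,*
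$$\|a\|_*^2:=(La,a)+\Lambda_0\|a\|^2\ \ge\ \|a\|^2 .$$
*Moreover, every smooth $a$ can be written as $a=v(u,Pa_0P)+a_1$. Here $u$ is a section of $\mathcal V$, $a_0$ is $\mathfrak{sp}(E_0)$-valued, and*
$$\|u\|_{H^1(\Sigma_t)}+\|a_0\|_{H^1(M)}+\varepsilon^{-1/2}\|a_1\|\lesssim\|a\|_* .\tag{2.12}$$

*Proof.* If $\sum\zeta_i^2=1$, the IMS localization formula gives
$$\sum(L(\zeta_ia),\zeta_ia)=(La,a)+\sum\big\||d\zeta_i|\,a\big\|^2 .$$
This localizes the first assertion. Once that assertion is known, the formula also shows that multiplication by a fixed cut-off function is bounded for $\|\cdot\|_*$. So we may assume that $a$ vanishes either for $|z|\le R_0/2$ or outside $\{|z|<R_0\}$. In the first case the curvature is $\lesssim1$ on the support of $a$, and we take $u=0$ and $a_0=P_0aP_0$.

In the second case, let $\tilde a$ denote $\omega^{1/2}a$, written in the frame obtained from $(e_a,\nu_\alpha)$ by parallel transport along normal geodesics. We take its norms with respect to $dy\,dz$, and put $Q=\int_{\Sigma_t}Q^\circ(\tilde a)$. We use four facts.

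* By (2.1), $g^{-1}\ge\frac12\sum D_a\otimes D_a+(1-C_0|z|^2)\sum\partial_\alpha\otimes\partial_\alpha$, where $C_0$ depends only on the geometry.
* In this frame the full connection differs from $\nabla^\circ$ by $\mathcal O(\rho)$ in vertical directions. Here we use $b\in\mathcal O(\varepsilon^2\rho^{-1})\subset\mathcal O(\rho)$.
* By (2.8), the normal, mixed and tangential curvature components are $F^\circ+\mathcal O(1)$, $\mathcal O(\rho^{-1})$ and $\mathcal O(1)$, respectively.
* After an integration by parts, the factor $\omega^{1/2}$ contributes a bounded potential.

Writing $\nabla_T$ for the horizontal gradient, we obtain
$$(La,a)\ge\tfrac14\|\nabla_T\tilde a\|^2+Q-C_0\|\rho\nabla^\circ\tilde a\|^2-\mathcal E,$$
$$\mathcal E\lesssim\|a\|\big(\|a\|+\|\rho\nabla^\circ\tilde a\|+\|\tilde a_T/\rho\|\big).$$
The inequalities of Hardy and Kato give $\|\tilde a_T/\rho\|^2\le Q$. Next apply (2.6) to $\rho\tilde a$. Since $\rho^2|F^\circ|\lesssim1$ and $\rho^2\le2R_0^2$, we get
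$$\|\rho\nabla^\circ\tilde a\|^2-8R_0^2\,Q\lesssim\|a\|^2 .$$
We fix $R_0$ with $8C_0R_0^2\le\frac14$. For a suitable $\Lambda_0\lesssim1$, Young's inequality yields
$$\|a\|_*^2\ge\tfrac14\big(\|\nabla_T\tilde a\|^2+Q\big)+\|a\|^2 .$$

Now write $\tilde a=Z(u)+a'$ on each normal space, with $a'$ normalized. The section $u$ is a fiber integral of $\tilde a$ against a kernel in $\mathcal O(\varepsilon\rho^{-3})$. This kernel and its horizontal derivatives have fiberwise $L^2$ norm $\lesssim1$. Since $Q^\circ(a')=Q^\circ(\tilde a)$, Lemma 2.3(b) and Hardy's inequality give
$$\|u\|_{H^1}+\|a'\|+\|\nabla_Ta'\|+\|\nabla^\circ a'\|+\|a'/\rho\|\lesssim\|a\|_* .$$
Put $a_0=\chi_{R_0}\omega^{-1/2}P_0a'P_0$. As $|\nabla P|\lesssim\rho^{-1}$, we have $\|a_0\|_{H^1}\lesssim\|a\|_*$. By (2.7) and (2.11), the remainder satisfies
$$|a_1|\lesssim\varepsilon\rho^{-2}|u|+\varepsilon\rho^{-1}|a'| .$$
This proves (2.12). $\square$

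## 3 From Approximate to True Solutions

Fix an admissible pair, and put $A=A(p,b)$ and $K=2n+5$.

In case (S) we also need approximate solutions of the linearized equation. Choose orthonormal eigenbases $\{u\}$ of $\mathcal J$, with respect to $\gamma$, and $\{\phi\}$ of $L_B$. List the pairs $(u,0)$ and $(0,P\phi P)$ as $(q_i^0,c_i^0)$, with eigenvalues $\lambda_i$. Put $v_i^0=v(q_i^0,c_i^0)$.

Choose $j_0\ge1$, independent of $\delta$, such that $\Lambda_0$ and the implicit factor in (2.12) are at most $\ell^{j_0}$ for small $\varepsilon_0$. Define
$$\Lambda=\ell^{3j_0+1},\qquad I_i=\{t\ge0:\lambda_i\le2\Lambda(t)\},\qquad\zeta_i(t)=\chi(\lambda_i/\Lambda(t)).$$
By Weyl's law, the number of indices with $t\in I_i$ is $\lesssim1$. By elliptic estimates, each derivative of the $i$-th eigensection is $\lesssim1$ on $I_i$, uniformly in $i$.

**Theorem 3.1.** *Assume that $\mathcal R(A)\in\mathcal O(\varepsilon^{K+1})$. In case (S), assume also that there are forms $\mathbf v_i=v_i+\varphi_i\,dt$ on $M\times I_i$ such that, uniformly in $i$,*
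$$\mathbf v_i\in\mathcal O(\varepsilon^{-2}),\qquad\|v_i-v_i^0\|\lesssim\varepsilon^{1/4},\qquad r_i:=D\mathcal R(A)\mathbf v_i-\lambda_iv_i\in\mathcal O(\varepsilon).\tag{3.1}$$
*If $\delta$ and then $\varepsilon_0$ are small, there is a smooth form $\mathbf a=a+\varphi\,dt$ on $X$ with*
$$\mathcal R(A+\mathbf a)=0,\qquad|\varphi|+|a|+|\nabla a|\le C\varepsilon^{n+3}.$$

*Proof.* In case (F) all sums over $i$ below are omitted.

*Step 1: Coercivity in case (S).* Fix $t$, and consider the indices with $\lambda_i\le\Lambda$. By Lemma 2.2, (2.7) and (2.11),
$$|(v_i^0,v_j^0)-\delta_{ij}|\lesssim\varepsilon^{1/2}.$$
For the mixed products we use $\|v(u,0)\|_{L^1}\lesssim\varepsilon$. By (3.1), the Gram matrix of the $v_i$ is therefore at least $\frac12$.

Decompose a form $w$ as in Proposition 2.4, and expand $u$ and $a_0$ in the eigenbases. The modes above $\Lambda$ contribute at most $C\ell^{j_0}\Lambda^{-1/2}\|w\|_*$ in $L^2$. The remainder $a_1$, and the replacement of $v_i^0$ by $v_i$, cost $\lesssim\varepsilon^{1/4}\|w\|_*$. For small $\delta$ this is less than the previous bound. Hence
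$$\|w\|^2\le2\sum_{\lambda_i\le\Lambda}(w,v_i)^2+C\ell^{2j_0}\Lambda^{-1}\|w\|_*^2 .$$
Multiply by $2\ell^{j_0}$. Since $\ell$ is large when $\varepsilon_0$ is small, we get
$$(Lw,w)+\Lambda\sum_i\zeta_i(w,v_i)^2\ \ge\ \ell^{j_0}\|w\|^2\ \ge\ (K\mu+1)\|w\|^2 .\tag{3.2}$$

*Step 2: An approximate inverse.* Let $f$ be continuous with $|f|\le\varepsilon^K$. Solve
$$\nabla_tw+Lw+\Lambda\sum_i\zeta_i(w,v_i)v_i=f,\qquad w(0)=0 .\tag{3.3}$$
The energy estimate gives $\|w\|\le C\varepsilon^K$. In case (S) this follows from (3.2). In case (F) it follows from Proposition 2.4 and Gronwall's inequality, because $\Lambda_0$ is bounded.

On parabolic cylinders of spatial radius $\varepsilon^2$, the rescaled operator $\nabla_t+L$ has uniformly bounded smooth coefficients in a suitable frame. The sum in (3.3) is $\lesssim\varepsilon^{K-2}$. Local parabolic estimates therefore give
$$|w|+\varepsilon^2|\nabla w|\le C\varepsilon^{K-n}.$$

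Next solve
$$\dot x_i+\lambda_ix_i=\Lambda\zeta_i(w,v_i)$$
by the rule leading to (2.3), with one fixed threshold below $K\mu$. Then $|x_i|\lesssim\varepsilon^K$. If $x_i$ is obtained by integration from $\infty$, then $\lambda_i\le K\mu\le\Lambda(0)$, and so $I_i=I$. Otherwise $x_i$ vanishes outside $I_i$. Hence
$$\mathcal Tf=w-(d_A^*w)\,dt+\sum_ix_i\mathbf v_i$$
is defined on all of $X$ and is linear in $f$. It satisfies the bound asserted for $\mathbf a$, since $K-n-2=n+3$. By (2.2), (3.1) and (3.3),
$$D\mathcal R(A)\mathcal Tf=\nabla_tw+Lw+\sum_i\big((\dot x_i+\lambda_ix_i)v_i+x_ir_i\big)=f+\sum_ix_ir_i .$$

*Step 3: The nonlinear equation.* The equation $\mathcal R(A+\mathcal Tf)=0$ becomes
$$f=-\mathcal R(A)-\sum_ix_ir_i-\mathcal Q(\mathcal Tf).$$
Consider the unit ball for the norm $\sup_X\varepsilon^{-K}|f|$. On this ball each term on the right is $\lesssim\varepsilon^{K+1}$, because $2(n+3)=K+1$. Differences satisfy the corresponding Lipschitz bound. So the right-hand side is a contraction of the ball.

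At the fixed point, $w$ solves a semilinear parabolic system, coupled locally in time to finitely many ordinary differential equations. Parabolic regularity shows that $\mathbf a=\mathcal Tf$ is smooth. $\square$

## 4 Approximate Solutions

### 4.1 Statement and Definitions

**Theorem 4.1.** *Let $\mathfrak s$ solve (1.4), and put $p_0=(\varepsilon_0\mathfrak s,0)$. Assume that $(p_0,0)$ is admissible. If $\delta$ and then $\varepsilon_0$ are small, there is an admissible pair $(p,b)$ with $p-p_0\in\mathcal O(\varepsilon^{5/4})$ that satisfies the hypotheses of Theorem 3.1.*

Put $\mathcal N(p,b)=\mathcal R(A(p,b))$. The obstruction to solving the inner problem is measured by the section $\Pi f$ of $\mathcal V$ defined by
$$\gamma(\Pi f,u)=\int_{N_{(y,t)}}\chi_{\sqrt\varepsilon}\ \langle f_\beta,Z(u)_\beta\rangle\,dz .$$
By (2.7),
$$\begin{gathered}\Pi\,\mathcal O(\rho^{-3})\subset\mathcal O(\varepsilon^{-1}),\qquad\Pi\,\mathcal O(\rho^{-2})\subset\mathcal O(1),\\ \Pi\,\mathcal O(\rho^{-1})\subset\mathcal O(\varepsilon^{1/2}),\qquad\Pi\,\mathcal O(1)\subset\mathcal O(\varepsilon^{3/2}).\end{gathered}\tag{4.1}$$
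The form $L^\circ(\chi_{\sqrt\varepsilon}Z(u))$ lies in $\mathcal O(\varepsilon\rho^{-5})$ and is supported where $|z|\sim\sqrt\varepsilon$. So (2.9), (4.1) and an integration by parts give
$$\Pi\mathcal Lc\in\mathcal O(\varepsilon^{(1-j)/2})\qquad\text{for }c\in\mathcal O(\rho^{-j}),\quad j=0,1 .\tag{4.2}$$

### 4.2 Compatibility Conditions

**Lemma 4.2.** *If $(p,b)$ is admissible, then $\mathcal N(p,b)$ has order $2$ and*
$$\Pi\mathcal N(p,b)-(D_t+\mathcal J)p\in\mathcal O(\varepsilon^{3/2}).$$

*Proof.* By (2.2), $\mathcal N(p,b)=\mathcal R(A_p)+\mathcal Lb+\mathcal O(\varepsilon^4\rho^{-3})$. The term $\mathcal Lb$ has order $2$, and $\Pi\mathcal Lb\in\mathcal O(\varepsilon^2)$ by (4.2). So we may assume $b=0$. Write $F=F_{A_p}$.

Use the pull-back connection $\hat\nabla$ of $T\Sigma_t\oplus N$ for the frame $(D_a,\partial_\alpha)$, coupled to $A_p$. Its torsion is vertical, is $O(|z|)$, and is nonzero only on pairs of horizontal vectors. Hence, for any two-form $\Phi$,
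$$(d_{A_p}^*\Phi)^J=-\omega^{-1}\hat\nabla_I(\omega\,\Phi^{IJ})+O(|z|)\,\Phi^{ab},\tag{4.3}$$
where $I,J$ run over both kinds of indices.

*Step 1: The order.* Apply $\iota_{\partial_t}+d_{A_p}^*$ to the two parts of $F=G+PF^WP$.

By (2.1), the estimates (2.8) remain valid with raised indices. So (4.3) shows that the contribution of $G$ lies in $\mathcal O(\varepsilon^2\rho^{-3})$, apart from the vertical terms
$$-H^\alpha F^\circ_{\alpha\beta}-\nabla^\circ_\alpha F^\circ_{\alpha\beta}+H^\alpha F^\circ_{\alpha\beta}=0 .$$
The first of these comes from the velocity of $\Sigma_t$, and the last from $\omega$.

The contribution of $PF^WP$ consists of $P\mathcal R(\nabla^W)P$ and of contractions of $P(\nabla P)F^WP$ and its adjoint. Since $\mathcal R(B)=0$, the first term lies in $\mathcal O(\varepsilon^2\rho^{-2})$. By (2.7), $P\nabla\psi\in\mathcal O(\varepsilon\rho^{-1})$ and $\psi^*F^WP\in\mathcal O(\varepsilon)$. By (2.4), the other terms therefore lie in $\mathcal O(\varepsilon^2\rho^{-3})$.

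*Step 2: The projection.* By (4.1) we may compute modulo $\mathcal O(1)$. From (2.1) and (2.8),
$$F^{\alpha\beta}=g_f^{\alpha\alpha'}g_f^{\beta\beta'}F_{\alpha'\beta'}+\mathcal O(\rho),\qquad F^{a\beta}=Z(D_ap)_\beta+\mathcal O(1),\qquad F^{ab}\in\mathcal O(1).$$
Let $d_f^*$ be the codifferential on the fibers for $A_p$ and $g_f$. By (2.1) and (4.3), the vertical part of $\mathcal R(A_p)$ is
$$Z(D_tp+\nabla^*\nabla p)-\sum_a(\nabla_{D_ap}Z)(D_ap)+\iota_{\mathcal Kz}F^\circ+d_f^*F+\mathcal O(1).\tag{4.4}$$
The first three terms lie in $\mathcal O(\varepsilon^2\rho^{-3})$ on all of $N$. Removing the cut-off in their projection costs $\mathcal O(\varepsilon^2)$. By Lemma 2.2 they produce all terms of $(D_t+\mathcal J)p$ except the one containing $F_B$.

*Step 3: The background term.* This is the interaction between an instanton and the self-dual curvature of the background, known from dimension four [20].

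Let $F^+$ be the $g_f$-self-dual part of $F$ on a fiber. Then $d_f^*F=2d_f^*F^+$ by the Bianchi identity, and
$$F^+=F_B^+(y,t)+\mathcal O(\varepsilon\rho^{-1}+\rho).$$
Modulo $\mathcal O(1)$, we may replace $d_f^*$ by the Euclidean codifferential of $\nabla^\circ$, and $F^+$ by its Euclidean self-dual part. Integrate by parts and use $d^+Z(u)=0$. The pairing with $\chi_{\sqrt\varepsilon}Z(u)$ becomes
$$2\int\langle F_B^+(y,t),\,d\chi_{\sqrt\varepsilon}\wedge Z(u)\rangle+\mathcal O(\varepsilon^{3/2}).$$
For $|z|\sim\sqrt\varepsilon$ and $u=(\sigma,\xi)$,
$$Z(u)=|z|^{-4}\big(s\,\bar z\,dz\,\sigma^*-\sigma\,d\bar z\,z\,s^*\big)+\mathcal O(\varepsilon^2\rho^{-4}).$$
Since $\int\partial_\alpha\chi_{\sqrt\varepsilon}\,z^\beta|z|^{-4}\,dz=-\frac{\pi^2}2\delta_{\alpha\beta}$, the main term equals
$$-\pi^2\langle F_B,\ s\Theta\sigma^*+\sigma\Theta s^*\rangle=8\pi^2\Big\langle\sum_{\alpha<\beta}F_B(\nu_\alpha,\nu_\beta)s\,\nu_\alpha^*\nu_\beta,\ \sigma\Big\rangle .$$
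This is the remaining term of $\gamma(\mathcal Jp,u)$. $\square$

We now linearize. Given $(q,c)$, put $p_\tau=p+\tau q$. Identify $E_p$ with $E_{p_\tau}$ by the unitary maps $U_\tau$ solving $\partial_\tau U=[\partial_\tau P,P]U$ with $U_0=1$. Put $b_\tau=U_\tau(b+\tau c)U_\tau^{-1}$. With this identification define
$$\mathbf v(q,c)=\partial_\tau A(p_\tau,b_\tau)\big|_{\tau=0}.$$
Since $U_\tau$ is parallel transport in $\tau$, the spatial part of $\mathbf v(q,c)$ is $v(q,c)$. Set
$$\mathcal M_\lambda(q,c)=\partial_\tau\mathcal N(p_\tau,b_\tau)\big|_{\tau=0}-\lambda v(q,c)=D\mathcal R(A(p,b))\,\mathbf v(q,c)-\lambda v(q,c).$$

**Lemma 4.3.** *Let $(p,b)$ be admissible, let $\mathcal N(p,b)$ have order $9/4$, and let $(q,c)$ have order $k$.*

(a) *$\mathcal M_\lambda(q,c)$ has order $k$, and $\Pi\mathcal M_\lambda(q,c)-(D_t+\mathcal J-\lambda)q\in\mathcal O(\varepsilon^{k-3/4})$.*

(b) *If $k\ge9/4$, then $(p_1,b_1)$ is admissible, and $\mathcal N(p_1,b_1)-\mathcal N(p,b)-\mathcal M_0(q,c)$ has order $k+\frac14$.*

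*Proof.* Add $\varepsilon^{2-k}\partial_\tau$ to the derivatives that define the weighted classes. In this extended sense $(p_\tau,b_\tau)$ is admissible at $\tau=0$. If $k\ge9/4$, it is admissible for all $\tau\in[0,1]$, because $|q|/|s|\lesssim\varepsilon^{1/4}$.

The proof of Lemma 4.2 uses only identities valid for every $\tau$, the product rule and fiber integration. It therefore holds in the extended classes. In other words, each $\tau$-derivative multiplies the weights in Lemma 4.2 by $\varepsilon^{k-2}$.

Taylor's formula now gives (b), since $2+2(k-2)\ge k+\frac14$. Likewise, $\partial_\tau\mathcal N$ has order $k$, and
$$\partial_\tau(\Pi\mathcal N)-(D_t+\mathcal J)q\in\mathcal O(\varepsilon^{k-1/2}).$$
Because $\mathcal N$ has order $9/4$, we have $(\partial_\tau\Pi)\mathcal N\in\mathcal O(\varepsilon^{k-3/4})$. Finally, $v(q,c)$ has order $k$, and $\Pi v(q,c)-q\in\mathcal O(\varepsilon^k)$ by (2.11), (4.1) and Lemma 2.2. This proves (a). $\square$

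### 4.3 The Outer Problem

**Lemma 4.4.** *Let $f\in\mathcal O(\varepsilon^k\rho^{-3})$ be $\mathfrak{sp}(E_0)$-valued on $M\times I'$, and let it vanish for $|z|\le\sqrt\varepsilon$. Then $(\nabla_t+L_B-\lambda)a=f$ has a smooth solution with*
$$a\in\mathcal O(\varepsilon^k\rho^{-1})\cap\mathcal O(\varepsilon^{k-1/4}\rho^{-1/2})\qquad\text{outside }\{|z|<\varepsilon\}.$$

*Proof.* Let $\rho_0$ equal $|z|$ near $Y$ and be smooth and positive elsewhere. Consider smooth vector fields $V_1,V_2,\dots$ on $X$ that are tangent to $Y$ and have constant $dt$-component. Let $V^l$ denote a product of $l$ covariant derivatives along such fields. With $\nabla$ spatial, we have
$$|\nabla^jV^lf|\lesssim w\,\rho_0^{-\theta-2-j}\qquad\text{for }(w,\theta)=(\varepsilon^k,1)\text{ and }(\varepsilon^{k-1/4},\tfrac12).\tag{4.5}$$

*Localization in time.* Extend $B$ and $\Sigma_t$ smoothly to slightly earlier times. Extend $f$ by Seeley's operator [17] along the flow of a global extension of $D_t$, so that it vanishes near the new initial time. This preserves (4.5). By a partition of unity, split $f$ into pieces supported in time intervals of length $h=h_0/(1+|\lambda|)$, where $h_0$ is small and fixed. Since $h^{-1}\lesssim1$, each piece satisfies (4.5).

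*One piece.* Solve the equation with zero initial value on an interval of length $3h$. There $e^{|\lambda|h}$ is bounded and $\varepsilon$ is comparable to a constant. Near $Y$,
$$(\partial_t-\Delta)\rho_0^{-\theta}=\theta(2-\theta)\rho_0^{-\theta-2}+O(\rho_0^{-\theta-1}).$$
Kato's inequality gives $(\partial_t-\Delta)|a|\le(C+|\lambda|)|a|+|f|$. Compare $|a|$ with a multiple of $e^{(C'+|\lambda|)t}\rho_0^{-\theta}$, with $t$ measured from the start of the interval. We obtain $|a|\lesssim w\rho_0^{-\theta}$. Interior estimates on cylinders of radius comparable to $\min(\rho_0,\sqrt h)$ then give $|\nabla^ja|\lesssim w\rho_0^{-\theta-j}$.

The commutator of $\nabla_{V_i}$ with $\nabla_t+L_B$ is a spatial operator of order at most two with smooth coefficients. By induction on $l$, the form $V^la$ thus solves an equation whose right-hand side satisfies the spatial bounds in (4.5). Hence
$$|\nabla^jV^la|\lesssim w\rho_0^{-\theta-j}\qquad\text{for all }j,l .$$

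*Summation.* Cut off each solution during the last third of its time interval, and add the results. Since $\rho_0^{-1}\in L^2(M)$, parabolic smoothing shows that the resulting error and each of its derivatives is $\lesssim\varepsilon^k$. Lemma 2.1 removes this error. $\square$

### 4.4 The Inner Problem and Matching

**Lemma 4.5.** *Let $(p,b)$ be admissible. Let $f$ have order $k$ on $I'$, with $\Pi f\in\mathcal O(\varepsilon^{k-3/4})$. Then there is $c\in\mathcal O(\varepsilon^k\rho^{-1})$ such that $\mathcal M_\lambda(0,c)-f$ has order $k+\frac14$.*

*Proof.* For such $c$ we have $\mathcal M_\lambda(0,c)=(\mathcal L-\lambda)c+\mathcal O(\varepsilon^{k+2}\rho^{-3})$ by (2.2). Split $f$ into $f_1=\chi_{\sqrt\varepsilon}f$ and $f_2=f-f_1$.

*Inner part.* We have $f_1\in\mathcal O(\varepsilon^k\rho^{-3})\cap\mathcal O(\varepsilon^{k+1/4}\rho^{-7/2})$. On each normal space, use Lemma 2.3(a) to solve
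$$L^\circ a_1=f_1-|F^\circ|^2Z(u).$$
Locally on $Y$, choose frames in which $s=|s|(1,0,\dots,0)$, and substitute $z=|s|x'-\eta$. This reduces the problem to one fixed instanton, whose solution operator commutes with derivatives in $(y,t)$. Since $\varepsilon\lesssim|s|$, the substitution changes weighted bounds only by factors $\lesssim1$. Lemma 2.3 with $\theta=1$ and $\theta=\frac32$ gives
$$a_1\in\mathcal O(\varepsilon^k\rho^{-1})\cap\mathcal O(\varepsilon^{k+1/4}\rho^{-3/2}).$$

The section $u$ is determined by
$$\int|F^\circ|^2\langle Z(u),Z(u')\rangle=\gamma(\Pi f,u')\qquad\text{for all }u' .$$
So $u\in\mathcal O(\varepsilon^{4+k-3/4})$, and $|F^\circ|^2Z(u)$ has order $k+\frac14$. Put $c_1=\chi_{R_0/2}\,a_1$. By (2.9) and the second bound for $a_1$, the error $(\mathcal L-\lambda)c_1-f_1$ has order $k+\frac14$.

*Outer part.* Apply Lemma 4.4 to $P_0f_2P_0$, and call the solution $a_2$. Put $c_2=(1-\chi_\varepsilon)Pa_2P$. By (2.7),
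$$PP_0f_2P_0P-f_2\in\mathcal O(\varepsilon^{k+1/2}\rho^{-3}).$$
The error in (2.10) and the error caused by $\chi_\varepsilon$ lie in
$$\mathcal O(\varepsilon\rho^{-3}\cdot\varepsilon^{k-1/4}\rho^{-1/2})\subset\mathcal O(\varepsilon^{k+1/4}\rho^{-3}).$$
Hence $c=c_1+c_2$ has the required properties. $\square$

**Corollary 4.6.** *Let $(p,b)$ be admissible, and let $\mathcal N(p,b)$ have order $9/4$. For every $f$ of order $k$ on $I'$, there is a pair $(q,c)$ of order $k$ such that $\mathcal M_\lambda(q,c)-f$ has order $k+\frac14$.*

*Proof.* By (4.1) and Lemma 2.1, the equation $(D_t+\mathcal J-\lambda)q=\Pi f$ has a solution $q\in\mathcal O(\varepsilon^{k-1})$. By Lemma 4.3(a), Lemma 4.5 applies to $f-\mathcal M_\lambda(q,0)$. $\square$

### 4.5 Proof of Theorem 4.1

*The nonlinear equation.* Since $(D_t+\mathcal J)p_0=0$, Lemma 4.2 shows that Lemma 4.5 applies to $-\mathcal N(p_0,0)$, with $k=2$ and $\lambda=0$. We obtain $b$ such that $\mathcal N(p_0,b)$ has order $9/4$. Here the terms nonlinear in $b$ have order $4$.

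Suppose that $\mathcal N(p,b)$ has order $k\ge9/4$. Apply Corollary 4.6 to $-\mathcal N(p,b)$, and replace $(p,b)$ by $(p_1,b_1)$. By Lemma 4.3(b), the new error has order $k+\frac14$. The section $p$ has changed by $\mathcal O(\varepsilon^{5/4})$. After a number of steps depending only on $n$, the error has order $K+4$, and so lies in $\mathcal O(\varepsilon^{K+1})$. We fix this pair $(p,b)$.

*The linearized equation in case (S).* Work on $I_i$ with $\lambda=\lambda_i$. We claim that $f_i=\mathcal M_{\lambda_i}(q_i^0,c_i^0)$ has order $1$, and that $\Pi f_i\in\mathcal O(\varepsilon^{1/4})$.

For a pair $(u,0)$ this is Lemma 4.3(a) with $k=1$. For a pair $(0,P\phi P)$ we have
$$f_i=(\mathcal L-\lambda_i)(P\phi P)+\mathcal O(\varepsilon^2\rho^{-2}),$$
and the claim follows from (2.10), (4.1) and (4.2).

Apply Lemma 4.5 to $-f_i$, and then apply Corollary 4.6 repeatedly until the error has order $4$. Let $\mathbf v_i=\mathbf v(q_i,c_i)$ for the corrected pair $(q_i,c_i)$. Then $r_i\in\mathcal O(\varepsilon)$. Moreover,
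$$q_i-q_i^0\in\mathcal O(\varepsilon^{1/4}),\qquad c_i-c_i^0\in\mathcal O(\varepsilon\rho^{-1}),$$
so $\|v_i-v_i^0\|\lesssim\varepsilon^{1/4}$. The bound $\mathbf v_i\in\mathcal O(\varepsilon^{-2})$ follows from (2.7) and the definition of $A(p,b)$. All estimates are uniform in $i$. This proves (3.1). $\square$

## 5 Main Result

**Theorem 5.1.** *Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge5$. Let $E_0\to M$ be a quaternionic Hermitian bundle of rank $r$, where $4r\ge n-2$.*

(a) *Let $B$ be a Yang–Mills connection on $E_0$, for instance the trivial connection on the trivial bundle. Let $\Sigma\subset M$ be a closed embedded minimal submanifold of codimension four whose normal bundle is orientable and spin.*

*Then there is a smooth $\mathrm{Sp}(r)$ solution $A$ of (1.1) on $M\times[0,\infty)$ such that, as $t\to\infty$, (1.2) holds and $A(t)\to B$ in $C^1_{\mathrm{loc}}(M\setminus\Sigma)$ modulo gauge. For some $\mu>0$,*
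$$C^{-1}e^{2\mu t}\le|F_{A(t)}|\le Ce^{3\mu t}\qquad\text{at every point of }\Sigma .$$

(b) *Let $B(t)$, $t\in[0,T]$, be a smooth solution of (1.1) on $E_0$. Let $\Sigma_t$, $t\in[0,T]$, be a smooth mean curvature flow of closed embedded submanifolds of codimension four whose normal bundle is orientable and spin.*

*Then, for small $\varepsilon>0$, there are smooth $\mathrm{Sp}(r)$ solutions $A_\varepsilon$ of (1.1) on $M\times[0,T]$, on a fixed bundle, with the following properties as $\varepsilon\to0$. For every $t\in[0,T]$, (1.2) holds with $(B(t),\Sigma_t)$, and $A_\varepsilon(t)\to B(t)$ in $C^1_{\mathrm{loc}}(M\setminus\Sigma_t)$ modulo gauge. Moreover, $\varepsilon^2|F_{A_\varepsilon}|\to\sqrt{48}\,|\mathfrak s|^{-2}$ uniformly on $Y$, where $\mathfrak s$ is a nowhere vanishing solution of (1.4).*

*Proof.* We first find a solution $\mathfrak s$ of (1.4) to which Theorem 4.1 applies. The bundle $\mathcal S$ has real rank $4r\ge m+2$.

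*Step 1: Case (F).* Evaluation at a point $(y,t)$ maps the smooth solutions of (1.4) onto $\mathcal S_{(y,t)}$. This is clear for $t=0$. If it failed for some $t>0$, a solution of the adjoint equation with a nonzero Dirac mass as terminal value would vanish at time $0$. This contradicts backward uniqueness for heat equations with smooth coefficients on a closed manifold.

By compactness, a finite-dimensional space $\mathcal F$ of solutions spans every fiber. The set of triples $(\mathfrak s,y,t)$ with $\mathfrak s\in\mathcal F$ and $\mathfrak s(y,t)=0$ is then a manifold of dimension
$$\dim\mathcal F+m+1-4r<\dim\mathcal F .$$
So almost every $\mathfrak s\in\mathcal F$ has no zeros.

*Step 2: Case (S).* Put $\delta'=\delta/(m+3)$. Let $\mathcal F$ be the span of the eigensections of $\mathcal J|_{\mathcal S}$ with eigenvalues in $[\mu,(1+\delta')\mu]$. We claim that $\mathcal F$ spans every fiber when $\mu$ is large.

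Let $s_l$ be an $L^2$-orthonormal eigenbasis with eigenvalues $\kappa_l$. For a unit vector $\sigma\in\mathcal S_y$ consider the measure
$$\mu^{-m/2}\sum_l\langle s_l(y),\sigma\rangle^2\,\delta_{\kappa_l/\mu}.$$
By the diagonal asymptotics of the heat kernel, its Laplace transform at $\tau>0$ tends to $(4\pi\tau)^{-m/2}$ as $\mu\to\infty$, uniformly in $(y,\sigma)$. By the continuity theorem for Laplace transforms, these measures converge to a positive multiple of $x^{m/2-1}dx$ on $(0,\infty)$, along any sequence of choices with $\mu\to\infty$. For large $\mu$ they therefore charge $(1,1+\delta')$. This proves the claim, and we fix such a $\mu$.

For $s_0$ in the unit ball of $\mathcal F$, put $\hat s=e^{\mu t}e^{-t\mathcal J}s_0$. All derivatives of $\hat s$ are bounded. The map $s_0\mapsto\hat s(y,t)$ is onto, with singular values at least $C^{-1}e^{-\delta'\mu t}$. Hence the set of $s_0$ with $|\hat s(y,t)|\le h$ has measure at most $C(he^{\delta'\mu t})^{m+2}$.

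Cover $\Sigma\times[j,j+1]$ by $Ch^{-m-1}$ balls of radius $h$. The set of $s_0$ for which $|\hat s|\le h$ somewhere on $\Sigma\times[j,j+1]$ then has measure at most
$$Ch\,e^{(m+2)\delta'\mu j}.$$
Take $h=h_0e^{-\delta\mu j}$ and sum over $j\ge0$. For small $h_0$, the sum is less than the measure of the ball. So there is a solution $\mathfrak s=e^{-t\mathcal J}s_0$ of (1.4) with
$$|\nabla^j\mathfrak s|\le C_je^{-\mu t},\qquad|\mathfrak s|\ge C^{-1}e^{-(1+\delta)\mu t},\tag{5.1}$$
where $\nabla$ includes time derivatives. Thus $\varepsilon_0\mathfrak s\in\mathcal O(\varepsilon)$ and $\varepsilon\le C\ell\,|\varepsilon_0\mathfrak s|$. The exponents of $\ell$ do not depend on $\delta$, so $(p_0,0)$ is admissible.

*Step 3: Conclusion.* In both cases, Theorems 4.1 and 3.1 give a connection $A=A(p,b)+\mathbf a$ with $\mathcal R(A)=0$. In temporal gauge it is a smooth solution of (1.1) on $E_p|_{t=0}$. The isomorphism class of this bundle does not depend on small $\varepsilon_0$, because the corresponding sections $\psi$ are homotopic without zeros.

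By (2.7), (2.8) and the bounds for $b$ and $\mathbf a$,
$$|F_{A(t)}-\chi_{R_0}F^\circ-F_B|\lesssim\varepsilon\rho^{-2}.\tag{5.2}$$
The right-hand side has $L^2$ norm $\lesssim\varepsilon^{1/2}$, and $\|\chi_{R_0}F^\circ\|_{L^1}\lesssim\varepsilon$. By Lemma 2.2,
$$|\chi_{R_0}F^\circ|^2\,d\mathrm{vol}\rightharpoonup8\pi^2\,\mathcal H^{n-4}|_{\Sigma_t}\qquad\text{as }\varepsilon\to0 .$$
This proves (1.2). In case (S), $\varepsilon_0$ is fixed, and $\varepsilon\to0$ means $t\to\infty$.

On compact sets away from $\Sigma_t$, identify $E_p$ with $E_0$ by the unitary part of $P_0|_{E_p}$. There $A-B$ and its first spatial derivatives are $\lesssim\varepsilon$. This gives the local convergence.

Finally, $p-p_0\in\mathcal O(\varepsilon^{5/4})$. By (5.2) and Lemma 2.2, on $Y$ we have
$$\Big|\,|\varepsilon_0\mathfrak s|^2|F_{A(t)}|-\sqrt{48}\,\Big|\lesssim\varepsilon^{1/4}.$$
This gives the last assertion of (b). Together with (5.1) and $\delta\le\frac12$, it also gives the last assertion of (a). $\square$

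**Remark 5.2.** The condition $4r\ge n-2$ was used only to find $\mathfrak s$. For $\mathrm{SU}(2)$ and $n\ge7$ the result is therefore conditional. Part (b) holds whenever (1.4) has a nowhere vanishing solution on $[0,T]$. This is the case for small $T$ if $\mathcal S|_{t=0}$ has a nowhere vanishing section. Part (a) holds whenever $\mathcal J|_{\mathcal S}$ has a nowhere vanishing eigensection with positive eigenvalue.

**Remark 5.3.** Direct sums of solutions are solutions. With a larger rank, Theorem 5.1 therefore realizes every finite sum $\sum k_j\Sigma_j$, $k_j\in\mathbb N$, of such minimal submanifolds or mean curvature flows. The $\Sigma_j$ may intersect.

## References

[1] N. Alikakos, P. Bates, X. Chen, *Convergence of the Cahn–Hilliard equation to the Hele-Shaw model*, Arch. Rational Mech. Anal. 128 (1994).

[2] M. Atiyah, V. Drinfeld, N. Hitchin, Yu. Manin, *Construction of instantons*, Phys. Lett. A 65 (1978).

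[3] M. Atiyah, N. Hitchin, I. Singer, *Self-duality in four-dimensional Riemannian geometry*, Proc. Roy. Soc. London A 362 (1978).

[4] M. Badran, *Nonabelian Higgs fields from minimal submanifolds*, arXiv:2610.35837.

[5] M. Badran, M. del Pino, *Solutions of the Ginzburg–Landau equations concentrating on codimension-2 minimal submanifolds*, arXiv:2211.03131.

[6] S. Brendle, *On the construction of solutions to the Yang–Mills equations in higher dimensions*, arXiv:math/0302093.

[7] J. Casey, C. H. Chan, M.-C. Hong, *The Yang–Mills flow in vector bundles over higher dimensional Riemannian manifolds*, arXiv:2610.38124.

[8] P. de Mottoni, M. Schatzman, *Geometrical evolution of developed interfaces*, Trans. Amer. Math. Soc. 347 (1995); X. Chen, *Spectrum for the Allen–Cahn, Cahn–Hilliard, and phase-field equations for generic interfaces*, Comm. Partial Differential Equations 19 (1994).

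[9] S. Donaldson, E. Segal, *Gauge theory in higher dimensions, II*, arXiv:0902.3239.

[10] M.-C. Hong, G. Tian, *Asymptotical behaviour of the Yang–Mills flow and singular Yang–Mills connections*, Math. Ann. 330 (2004).

[11] C. Kelleher, J. Streets, *Singularity formation of the Yang–Mills flow*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018), and corrigendum.

[12] R. Lockhart, R. McOwen, *Elliptic differential operators on noncompact manifolds*, Ann. Scuola Norm. Sup. Pisa 12 (1985); for Hölder spaces, R. Mazzeo, *Elliptic theory of differential edge operators I*, Comm. Partial Differential Equations 16 (1991).

[13] G. Oliveira, A. Waldron, *Yang–Mills flow on special-holonomy manifolds*, arXiv:1812.10866.

[14] H. Osborn, *Semiclassical functional integrals for self-dual gauge fields*, Ann. Physics 135 (1981).

[15] D. Parise, A. Pigati, D. Stern, *The parabolic U(1)-Higgs equations and codimension-two mean curvature flows*, arXiv:2307.15134.

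[16] A. Schlatter, M. Struwe, A. S. Tahvildar-Zadeh, *Global existence of the equivariant Yang–Mills heat flow in four space dimensions*, Amer. J. Math. 120 (1998).

[17] R. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).

[18] B. Sibley, R. Wentworth, *Analytic cycles, Bott–Chern forms, and singular sets for the Yang–Mills flow on Kähler manifolds*, arXiv:1402.3808.

[19] Y. Sire, J. Wei, Y. Zheng, *Infinite time bubbling for the SU(2) Yang–Mills heat flow on $\mathbb R^4$*, arXiv:2208.13875.

[20] C. Taubes, *Path-connected Yang–Mills moduli spaces*, J. Differential Geom. 19 (1984); C. Callan, R. Dashen, D. Gross, *Toward a theory of the strong interactions*, Phys. Rev. D 17 (1978).

[21] G. Tian, *Gauge theory and calibrated geometry, I*, Ann. of Math. 151 (2000).

[22] A. Waldron, *Uhlenbeck compactness for Yang–Mills flow in higher dimensions*, arXiv:1812.10863.

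[23] T. Walpuski, *$G_2$-instantons, associative submanifolds, and Fueter sections*, arXiv:1205.5350; *Spin(7)-instantons, Cayley submanifolds, and Fueter sections*, arXiv:1409.6705.
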